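# EVERY COUNTABLE SUBGROUP OF $\mathbb R_+^*$ IS THE FUNDAMENTAL GROUP OF A PROPERTY (T) FACTOR

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem going back to A. Connes, a II$_1$ factor with property (T) has countable fundamental group. We prove the converse: every countable subgroup of $\mathbb R_+^*$ is the fundamental group of a II$_1$ factor with property (T). The proof is based on a construction which lifts any Borel action of a countable group to a bundle that is rigid in the sense of S. Popa, and whose fibers remember the orbits of the action. We also show that every countable subgroup of $\mathbb R_+^*$ is contained in the fundamental group of the equivalence relation induced by a free, ergodic, rigid action of a property (T) group.

## 0. Introduction.

The *fundamental group* $\mathcal F(M)$ of a II$_1$ factor $M$, introduced by Murray and von Neumann ([MvN43]), consists of the numbers $t>0$ for which the amplification $M^t$ is isomorphic to $M$. The first restriction on this invariant came from Kazhdan's property (T). In [Co80], A. Connes proved that the factor of an ICC property (T) group has countable fundamental and outer automorphism groups. The same holds for every II$_1$ factor with property (T) in the sense of Connes and Jones ([CJ85], [Po86]). This leaves the problem of deciding which countable groups occur.

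For outer automorphism groups, Chifan, Ioana, Osin and Sun showed that all of them do ([CIOS23b]). Much less is known about fundamental groups. The first calculations for property (T) factors were made in [CDHK24], and further ones in [CIOS23a]. In these examples the fundamental group is trivial. Whether it can be non-trivial was open until very recently, when Y. Suzuki constructed, for each positive rational $t$, a property (T) factor whose fundamental group contains $t$ ([Suz26]). He asked whether the fundamental group of a property (T) factor can fail to be finitely generated, and whether it can contain an irrational number.

Our main result solves the realization problem completely, and in particular answers both questions.

**0.1 Theorem.** *Let $H$ be a countable subgroup of $\mathbb R_+^*$. Then there exists a separable II$_1$ factor $M$ with property (T) such that $\mathcal F(M)=H$.*

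*Moreover, there are $2^{\aleph_0}$ such factors which are pairwise not stably isomorphic, and each of which has a unique Cartan subalgebra up to unitary conjugacy.*

Without property (T), factors whose fundamental group is countable and contains a given countable set were found in [GN87]. Popa then realized the trivial group ([Po06a]) and all countable groups ([Po06b], see also [IPP08]), while Popa and Vaes realized many uncountable ones ([PV10]). These calculations use deformations of the factor, which property (T) excludes.

Our starting point is Popa's notion of *rigidity* for actions ([Po06a]). The crossed product of a free, ergodic, probability measure preserving action has property (T) exactly when the group has property (T) and the action is rigid. In [Io09], A. Ioana described rigidity in terms of almost invariant measures and, with Y. Shalom, used this to obtain new property (T) factors. On the other hand, Popa and Vaes showed that the action $\mathrm{SL}_n(\mathbb Z)\curvearrowright\mathbb R^n$, $n\geq4$, gives an equivalence relation with Zimmer's property (T) and fundamental group $\mathbb R_+^*$, the symmetries being the dilations ([PV11]). By Connes' theorem, the associated factor cannot have property (T). What it lacks is rigidity. The next result lets us supply rigidity while keeping exactly a prescribed countable group of dilations.

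**0.2 Proposition.** *Let a countable group $Q$ act by Borel automorphisms on a standard Borel space $V$. Then there are a property (T) group $\Lambda$, a compact metrizable abelian group $K$, and a Borel action of $\Lambda\times Q$ on $V\times K$, which is affine on fibers and covers the trivial action of $\Lambda$ and the given action of $Q$, such that:*

*(a) for every $\Lambda$-invariant probability measure $\nu$, the inclusion $L^\infty(V\times K,\nu)\subset L^\infty(V\times K,\nu)\rtimes\Lambda$ is rigid;*

*(b) the fibers over $v$ and $v'$, with their Haar measures, are isomorphic $\Lambda$-spaces if and only if $v'\in Qv$.*

The fibers are affine actions of elementary matrix groups over a non-commutative ring, of the same type as those in [Suz26]. As there, property (T) comes from theorems of Kassabov and of Ershov and Jaikin-Zapirain. The new point is to let the translation part depend on $v$ and record the orbit $Qv$. That a rigid action can have a diffuse algebra of invariant functions was observed by Ioana and Vaes ([IV10]).

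Let us outline the proof of Theorem 0.1. We apply Proposition 0.2 to $V=\mathbb R^5$ and to the group generated by $\mathrm{SL}_5(\mathbb Z)$ and the dilations with determinant in $H$. The factor $M$ is a finite corner of $L^\infty(\mathbb R^5\times K)\rtimes W$, where $W$ is a suitable group mapping onto $\Lambda\times\mathrm{SL}_5(\mathbb Z)$. It has property (T) by (a) and [PV11], and the dilations give $H\subset\mathcal F(M)$.

For the opposite inclusion, we take $W$ to be a wreath-like product over a hyperbolic group. As in [CIOS23a], this allows us to use the Cartan rigidity of [PV14] together with Popa's cocycle superrigidity theorem. We find that an isomorphism $M\cong M^t$ induces a transformation of $\mathbb R^5$ which scales the measure by $t$ and matches the fibers. The invariant behind (b) forces this transformation to move almost every point within its $Q$-orbit, so that $t\in H$.

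Proposition 0.2 also answers the questions of [Suz26] within the class of group measure space factors.

**0.3 Theorem.** *Let $H$ be a countable subgroup of $\mathbb R_+^*$. Then there is a free, ergodic, rigid, probability measure preserving action $G\curvearrowright(Y,\nu)$ of a property (T) group such that $H$ is contained in the fundamental group of the orbit equivalence relation. In particular, $L^\infty(Y,\nu)\rtimes G$ has property (T) and its fundamental group contains $H$.*

Section 1 collects the results that we quote. Proposition 0.2 is proved in Section 2. We construct our factors in Section 3 and calculate their fundamental groups in Section 4. Section 5 contains the proof of Theorem 0.3, and Section 6 some remarks.

## 1. Preliminaries.

All von Neumann algebras have separable predual.

**1.1 Rigidity and property (T).** Let $(M,\tau)$ be a finite von Neumann algebra and $\mathcal H$ a Hilbert $M$-bimodule. A vector $\xi$ is *tracial* if $\langle x\xi,\xi\rangle=\langle\xi x,\xi\rangle=\tau(x)$ for all $x\in M$. A sequence $\xi_n$ is *almost central* if $\|x\xi_n-\xi_nx\|\to0$ for all $x\in M$. An inclusion $B\subset M$ is *rigid* if for every almost central sequence of tracial vectors $\xi_n$ there are $B$-central vectors $\eta_n$ with $\|\eta_n-\xi_n\|\to0$ ([Po06a]).

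A II$_1$ factor $M$ has *property (T)* if $M\subset M$ is rigid. For this it suffices that every bimodule with an almost central sequence of tracial vectors has a non-zero $M$-central vector ([CJ85], [PePo05]; see [Io09, 1.3.2] for the reduction to tracial vectors).

If $B$ is generated by the image of a homomorphism $\rho$ from a property (T) group to $\mathcal U(B)$, then $B\subset M$ is rigid. Indeed, apply property (T) to the representation $\xi\mapsto\rho(g)\xi\rho(g)^*$.

**1.2 The linear action of $\mathrm{SL}_5(\mathbb Z)$.** Throughout, $\Sigma=\mathrm{SL}_5(\mathbb Z)$ and $U=[0,1]^5$. Every normal subgroup of $\Sigma$ is trivial or of finite index ([Ma91]). The action $\Sigma\curvearrowright\mathbb R^5$ is essentially free, and the diagonal action on $\mathbb R^5\times\mathbb R^5$ is ergodic for Lebesgue measure (see [PV11, Section 5]).

Let $\mathcal S$ be the restriction of the orbit equivalence relation to $U$. By [PV11, Theorem 1.1], $\mathcal S$ has *property (T) in the sense of Zimmer*. This means the following. Let $c:\mathcal S\to\mathcal U(\mathcal L)$ be a unitary cocycle, and let $\zeta_n$ be Borel maps from $U$ to the unit sphere of $\mathcal L$ such that $\|\zeta_n(v)-c(v,v')\zeta_n(v')\|\to0$ for almost all $(v,v')\in\mathcal S$. Then there is a Borel map $\zeta$ to the unit sphere with $\zeta(v)=c(v,v')\zeta(v')$ almost everywhere.

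**1.3 Cartan subalgebras and cocycles.** For subalgebras $D,B$ of a finite von Neumann algebra $M$, we write $D\not\prec_MB$ if there are unitaries $d_n\in D$ with $\|E_B(xd_ny)\|_2\to0$ for all $x,y\in M$. Otherwise we write $D\prec_MB$ ([Po06b]). We will use three theorems.

(i) If $D,B$ are Cartan subalgebras of a II$_1$ factor $M$ and $D\prec_MB$, then they are unitarily conjugate ([Po06a, A.1]).

(ii) Let $\Gamma$ be a hyperbolic group, $M$ a finite von Neumann algebra, and $D\subset M\bar\otimes L\Gamma$ an amenable subalgebra with $D\not\prec M\otimes1$. Then the algebra $\mathcal N$ generated by the normalizer of $D$ is amenable relative to $M\otimes1$. In particular, there is an $\mathcal N$-central state on $M\bar\otimes\mathbb B(\ell^2\Gamma)$ ([PV14, Theorem 1.4]).

(iii) Let $N$ be an infinite property (T) group acting on a countable set $I$ with finite stabilizers. Then every cocycle for the generalized Bernoulli action $N\curvearrowright\mathbb T^I$ with values in a countable group is cohomologous to a homomorphism ([Po07, Theorem 0.1]).

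**1.4 Wreath-like products.** The next lemma combines two known constructions.

**Lemma.** *Let $P$ be a finitely presented group containing $\mathbb Z^2$. Then there are a countable group $W$, an abelian normal subgroup $A$, and an infinite normal subgroup $N$ of $\Gamma=W/A$, such that:*

*(i) $\Gamma$ is hyperbolic and ICC, and $\Gamma/N\cong P$;*

*(ii) the preimage of $N$ in $W$ has property (T), and hence so does $N$;*

*(iii) $A\cong\mathbb Z[I]$ as a $\Gamma$-module, where $I$ is a transitive $\Gamma$-set with finite stabilizers.*

*Proof.* By [BO08, Corollary 1.2] (see also [OW07]), $P=\tilde\Gamma/\tilde N$, where $\tilde\Gamma$ is torsion-free hyperbolic and $\tilde N$ has property (T). As $P$ is not hyperbolic, we can choose $h\in\tilde N\setminus\{e\}$. Let $J\subset\tilde N$ be the normal closure of $h^k$ in $\tilde\Gamma$.

For large $k$, the group $\Gamma=\tilde\Gamma/J$ is hyperbolic and ICC ([CIOS23a, Theorem 1.4]). Also, the module $J/[J,J]$ is induced from the trivial module $\mathbb Z$ of the finite group $E(h)/\langle h^k\rangle$, where $E(h)$ is the maximal cyclic subgroup containing $h$ ([Sun20, Corollary 2.8]). Put $W=\tilde\Gamma/[J,J]$, $A=J/[J,J]$ and $N=\tilde N/J$. The group $N$ is infinite because $P$ is not hyperbolic. $\square$

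We record two consequences. First, a non-trivial normal subgroup of $\Gamma$ is infinite, hence non-elementary. Its centralizer is then finite and normal, hence trivial. Second, $\Gamma$ acts faithfully on $I$, so its action on $X=\hat A=\mathbb T^I$ is essentially free and mixing.

## 2. A construction of rigid bundles.

For a unital ring $R$, let $\mathrm{EL}_3(R)$ be the group generated by the elementary $3\times3$ matrices. Let $\Lambda(R)$ be the group of $4\times4$ matrices

$$\lambda=\begin{pmatrix}1&r\\0&g\end{pmatrix},\qquad r\in R^3\text{ a row},\quad g\in\mathrm{EL}_3(R).$$

It acts on columns $(z,d)\in R\oplus R^3=R^4$ by $\lambda(z,d)=(z+rd,gd)$.

**2.1 Lemma.** *If $R$ is finitely generated, then $\Lambda(R)$ has property (T). Moreover, if a countable property (T) group $L$ maps onto $\Lambda(R)$, then $L\ltimes R^4$ has property (T).*

*Proof.* The group $\mathrm{EL}_3(R)$ has property (T) by [EJ10], and the pair $(\mathrm{EL}_3(R)\ltimes R^3,R^3)$ has relative property (T) by [Ka07]. Thus $L'=\mathrm{EL}_3(R)\ltimes(0\oplus R^3)$ has property (T). The same argument for the opposite ring applies to $\Lambda(R)$.

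In $\Lambda(R)\ltimes R^4$, the element $(z,0)$ is the commutator of the matrix with $r=(z,0,0)$, $g=1$, and the vector $(0,e_1)\in L'$. Hence every element of $\Lambda(R)\ltimes R^4$ is a product of at most six elements of $\Lambda(R)\cup L'$. It follows that this group has property (T).

Finally, the criterion of [Io09, Theorem 6.1] (see also [CT09]) shows that relative property (T) for $(L\ltimes R^4,R^4)$ depends only on the image of $L$ in $\mathrm{Aut}(R^4)$. So this pair has relative property (T). Since $L$ has property (T), so does $L\ltimes R^4$. $\square$

**2.2 Notations.** Fix a Cantor set $C\subset(0,1)$ such that $C\cup\{1\}$ is linearly independent over $\mathbb Q$. Such a set exists by Mycielski's theorem ([Ke95, 19.1]). Let $Q\curvearrowright V$ be as in Proposition 0.2, and let $f:V\to C$ be an injective Borel map.

Embed $Q$ in a two-generator group $\tilde Q$ ([HNN49]), and put

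$$R=\mathbb Z[\tilde Q],\qquad\Lambda=\Lambda(R),\qquad K=\mathrm{Hom}(R^3,\mathbb R/\mathbb Z).$$

For $v\in V$, define an additive map $\chi_v:R\to\mathbb R/\mathbb Z$ by

$$\chi_v(q)=f(qv)\quad(q\in Q),\qquad\chi_v(q)=0\quad(q\in\tilde Q\setminus Q).$$

Then $\chi_{qv}(z)=\chi_v(zq)$ for $q\in Q$ and $z\in R$. Since $\chi_v(1)=f(v)$, the formula

$$\iota(v,k)(z,d)=\chi_v(z)+k(d)$$

defines a Borel injection $\iota$ of $V\times K$ into the dual group of $R^4$.

The left action of $\Lambda$ on $R^4$ commutes with right multiplication by $Q$. Both dual actions preserve the image of $\iota$. We thus get an action of $\Lambda\times Q$ on $V\times K$, given by

$$\lambda^{-1}(v,k)=\big(v,\ d\mapsto k(gd)+\chi_v(rd)\big),\qquad q(v,k)=\big(qv,\ d\mapsto k(dq)\big).\tag{2.a}$$

We denote by $S_f(v)\subset\mathbb R$ the $\mathbb Q$-linear span of $\{1\}\cup f(Qv)$. By the choice of $C$,

$$S_f(v)\cap C=f(Qv).\tag{2.b}$$

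**2.3 Proposition.** *(a) Let $\nu$ be a $\Lambda$-invariant probability measure on $V\times K$, and let $L$ be a countable property (T) group mapping onto $\Lambda$. Suppose that a finite von Neumann algebra $M$ contains $L^\infty(V\times K,\nu)$ and a unitary representation of $L$ implementing its action. Then the algebra $B$ which they generate is rigid in $M$.*

*(b) Let $v\in V$, $\lambda\in\Lambda$, and let $\beta$ be an automorphism of a compact metrizable abelian group $X$. If $e^{2\pi i\alpha}$ is an eigenvalue of $\lambda\times\beta$ on $L^2(\{v\}\times K\times X)$, then $\alpha\in S_f(v)$.*

*(c) If $\lambda$ is given by $r=(1,0,0)$ and $g=1$, then $e^{2\pi if(v)}$ is such an eigenvalue, for every $v$ and $\beta$.*

*Proof.* (a) To $a\in R^4$ associate the function $\hat a(v,k)=\exp(2\pi i\,\iota(v,k)(a))$. The map $a\mapsto\hat a$ is an equivariant homomorphism. These countably many Borel functions separate points, so they generate $L^\infty(V\times K,\nu)$. Hence $B$ is generated by an image of $L\ltimes R^4$, and we conclude by 2.1 and 1.1.

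(b) Write $\varepsilon_d(k)=\exp(2\pi ik(d))$ for $d\in R^3$. On the fiber over $v$, formula (2.a) gives

$$\varepsilon_d\circ\lambda^{-1}=\exp(2\pi i\chi_v(rd))\,\varepsilon_{gd}.\tag{2.c}$$

Thus the unitary $F\mapsto F\circ(\lambda\times\beta)^{-1}$ permutes the characters of $K\times X$, up to scalars in the group $\exp(2\pi i\chi_v(R))$. The Fourier coefficients of an eigenvector have constant modulus along each orbit of this permutation. They are square summable, so they are non-zero on some finite orbit, say of length $m$. Then $e^{2\pi im\alpha}$ is the product of the scalars along that orbit. Therefore $m\alpha\in S_f(v)$, and so $\alpha\in S_f(v)$.

(c) Take $d=e_1$ in (2.c). $\square$

*Proof of Proposition 0.2.* Part (a) follows from 2.3(a). Each $q\in Q$ gives an isomorphism between the fibers over $v$ and $qv$. Conversely, if the fibers over $v$ and $v'$ are isomorphic, then $f(v')\in S_f(v)$ by 2.3(b) and (c). Hence $v'\in Qv$, by (2.b) and the injectivity of $f$. $\square$

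## 3. The factors associated to a countable subgroup of $\mathbb R_+^*$.

**3.1 Notations.** Every countable property (T) group is a quotient of a finitely presented one ([Sh00, Theorem 6.7]). By 2.1, we can therefore fix a finitely presented property (T) group $\Lambda_0$ mapping onto $\Lambda(\mathbb Z[\mathbb F_2])$. Apply Lemma 1.4 to $P=\Lambda_0\times\Sigma$, obtaining $W,A,\Gamma,N$ and $X=\hat A$.

Let $\Gamma_1\subset\Gamma$ and $W_1\subset W$ be the kernels of the maps onto $\Sigma$. The group $W_1$ is an extension of two property (T) groups, so $W_1$ and $\Gamma_1$ have property (T).

Now fix a countable subgroup $H\subset\mathbb R_+^*$ and an injective Borel map $f:\mathbb R^5\to C$. Apply 2.2 to $V=\mathbb R^5$ and

$$Q=\{sg\mid g\in\Sigma,\ s>0,\ s^5\in H\}\subset\mathrm{GL}_5(\mathbb R).$$

Note that $\det Q=H$. Since $R$ is a quotient of $\mathbb Z[\mathbb F_2]$, the group $\Lambda_0$ maps onto $\Lambda$. Hence $\Gamma$ and $W$ act on $Y=\mathbb R^5\times K$ through $\Lambda\times\Sigma\subset\Lambda\times Q$. Finally, let $\Gamma$ act diagonally on

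$$Z=Y\times X=\mathbb R^5\times K\times X.$$

We endow $Y$ and $Z$ with the products of the Lebesgue and Haar measures. These are invariant, and we denote the measure on $Z$ by $\mu$.

**3.2 Lemma.** *The action $\Gamma\curvearrowright(Z,\mu)$ is essentially free and ergodic, and $\Gamma_1$ acts ergodically on each fiber $\{v\}\times K\times X$. Every equivariant measurable map from $Z$ to a countable $\Gamma$-set is essentially constant.*

*Proof.* Freeness holds already on $X$. Consider a bounded $\Gamma$-invariant function on $Z\times Z$. The infinite group $N$ acts trivially on $Y$ and is mixing on $X$, so the function does not depend on the $X$-coordinates.

The subgroup $\mathrm{SL}_3(\mathbb Z)\subset\Lambda$ acts trivially on $\mathbb R^5$, and by automorphisms independent of $v$ on $K$. Since $R$ is torsion-free, all its orbits on the non-trivial characters of $K\times K$ are infinite. So the function does not depend on the $K$-coordinates either, and it is constant by 1.2. The first two reductions also prove the assertion about $\Gamma_1$.

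Finally, if $F$ is an equivariant map to a countable set, then $\{(z,z')\mid F(z)=F(z')\}$ is invariant and non-null, hence co-null. $\square$

Put $\mathcal M=L^\infty(Y)\rtimes W$, with canonical unitaries $u_w$. As $A$ acts trivially on $Y$, we have

$$\mathcal A:=L^\infty(Y)\rtimes A=L^\infty(Z).$$

Choose a lift $\tilde\gamma\in W$ of each $\gamma\in\Gamma$, with $\tilde e=e$. Every $x\in\mathcal M$ has a Fourier expansion $\sum_\gamma x_\gamma u_{\tilde\gamma}$ with $x_\gamma\in\mathcal A$, and $u_{\tilde\gamma}$ implements the action of $\gamma$ on $Z$. By 3.2, $\mathcal M$ is a II$_\infty$ factor with trace $\mathrm{Tr}(x)=\int x_e\,d\mu$. Also, $\mathcal A$ is a Cartan subalgebra, whose equivalence relation is the orbit relation of $\Gamma\curvearrowright Z$.

We view $L^\infty(\mathbb R^5)\subset\mathcal A$. The projection $p=1_U$ has trace one, and we define

$$M=M_f=p\mathcal Mp.$$

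**3.3 Proposition.** *The II$_1$ factor $M$ has property (T), and $H\subset\mathcal F(M)$.*

*Proof.* A scalar matrix $s\in Q$ commutes with the action of $W$ on $Y$ and multiplies the measure by $s^5$. It therefore defines an automorphism of $\mathcal M$ scaling $\mathrm{Tr}$ by $s^5$. This shows that $H\subset\mathcal F(M)$.

Let $\xi_n$ be an almost central sequence of tracial vectors in an $M$-bimodule, which we may take separable. Since $\mathcal M\cong M\bar\otimes\mathbb B(\ell^2)$, this bimodule is of the form $p\mathcal Hp$ for an $\mathcal M$-bimodule $\mathcal H$.

Put $B=L^\infty(Y)\rtimes W_1$, and let $\mathcal H_B$ be the space of $B$-central vectors in $\mathcal H$. Note that $L^\infty(\mathbb R^5)$, and in particular $p$, lies in the center of $B$. By 2.3(a), the inclusion $Bp\subset M$ is rigid. So there are $\eta_n\in p\mathcal H_B$ with $\|\eta_n-\xi_n\|\to0$.

If $w\in W$ has image $g\in\Sigma$, set $\pi(g)\eta=u_w\eta u_w^*$ for $\eta\in\mathcal H_B$. This is a well defined unitary representation of $\Sigma$ on $\mathcal H_B$, covariant for the action of $L^\infty(\mathbb R^5)$. Disintegrating and using ergodicity, we get a Hilbert space $\mathcal L$ and a unitary cocycle $c$ such that

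$$\mathcal H_B=L^2(\mathbb R^5,\mathcal L),\qquad(\pi(g)\eta)(v)=c(v,g^{-1}v)\eta(g^{-1}v).$$

Let $x_w=pu_wp\in M$. For $\eta\in p\mathcal H_B$ we have $x_w\eta-\eta x_w=(1_U\pi(g)\eta-1_{gU}\eta)u_w$. Hence

$$\|x_w\eta-\eta x_w\|^2=\int_{U\cap gU}\|c(v,g^{-1}v)\eta(g^{-1}v)-\eta(v)\|^2\,dv.\tag{3.a}$$

For $\eta=\eta_n$, the left side tends to zero. Moreover, since $\xi_n$ is tracial,

$$\int_U\big|\,\|\eta_n(v)\|^2-1\big|\,dv\leq(1+\|\eta_n\|)\,\|\eta_n-\xi_n\|\to0.$$

Pass to a subsequence along which all these integrands tend to zero almost everywhere, and normalize $\eta_n(v)$. By 1.2, there is an invariant field of unit vectors $\zeta:U\to\mathcal L$. As an element of $p\mathcal H_B$, it commutes with $Bp$ and, by (3.a), with every $x_w$. These generate $M$, so $\zeta$ is a non-zero $M$-central vector. $\square$

**3.4 Proposition.** *Every Cartan subalgebra $D$ of $M$ is unitarily conjugate to $\mathcal Ap$.*

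*Proof.* Denote by $\ell_\gamma$ the canonical unitaries of $L\Gamma$. The formula $\Delta(au_{\tilde\gamma})=au_{\tilde\gamma}\otimes\ell_\gamma$, for $a\in\mathcal A$, defines a normal trace preserving embedding $\mathcal M\to\mathcal M\bar\otimes L\Gamma$. It maps $M$ unitally into $M\bar\otimes L\Gamma$.

Suppose that $D\not\prec_M\mathcal Ap$, and let $d_n\in D$ be unitaries witnessing this. For every $\gamma$, the Fourier coefficient $(d_n)_\gamma=E_{\mathcal Ap}(d_n\,pu_{\tilde\gamma}^*p)$ tends to zero in $\|\cdot\|_2$. It follows that $\|E_{M\otimes1}(x\Delta(d_n)y)\|_2\to0$, first for $x,y$ of the form $b\otimes\ell_\gamma$ and then for all $x,y$. Thus $\Delta(D)\not\prec M\otimes1$.

By 1.3(ii), there is a $\Delta(M)$-central state on $M\bar\otimes\mathbb B(\ell^2\Gamma)$. For $\gamma\in\Gamma_1$, the element $u_{\tilde\gamma}p\otimes\ell_\gamma$ is a unitary of $\Delta(M)$. So the state restricts to a $\Gamma_1$-invariant mean on $1\otimes\ell^\infty\Gamma$. This is impossible, because $\Gamma_1$ is an infinite property (T) group. Hence $D\prec_M\mathcal Ap$, and 1.3(i) applies. $\square$

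## 4. Main result.

We keep the group $H$ and the notations of Section 3.

**4.1 Theorem.** *Let $f_1,f_2:\mathbb R^5\to C$ be injective Borel maps which are either equal or have disjoint images. If $M_{f_1}\cong M_{f_2}^t$ for some $t>0$, then $f_1=f_2$ and $t\in H$.*

*Proof.* By symmetry we may assume that $t\leq1$. Write $Z_i=Y_i\times X$ for the $\Gamma$-space associated to $f_i$, and $\mathcal A_i=L^\infty(Z_i)$. We have an isomorphism $M_{f_1}\cong p'M_{f_2}p'$, where $p'\in\mathcal A_2p$ has trace $t$. By 3.4, we can arrange that it carries $\mathcal A_1p$ onto $\mathcal A_2p'$.

By [FM77], it induces an isomorphism $\Phi$ between the orbit relations restricted to the supports of $p$ and $p'$. This map multiplies the measure by $t$. Choose a Borel map $\gamma:Z_1\to\Gamma$ such that $\gamma(z)z$ lies in the support of $p$ for almost all $z$, and set $\Psi(z)=\Phi(\gamma(z)z)$. Outside a null set, $\Psi:Z_1\to Z_2$ has the following properties:

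(1) $\Psi(z')\in\Gamma\Psi(z)$ if and only if $z'\in\Gamma z$;

(2) $Z_1$ has a countable Borel partition, on each piece of which $\Psi$ is injective and multiplies the measure by $t$.

By freeness, the equation $\Psi(\gamma z)=c(\gamma,z)\Psi(z)$ defines a cocycle $c:\Gamma\times Z_1\to\Gamma$. For a Borel map $\varphi:Z_1\to\Gamma$, replacing $\Psi(z)$ by $\varphi(z)\Psi(z)$ preserves (1) and (2). We may therefore replace $c$ by any cohomologous cocycle.

**Step 1.** *We can assume that $c(\gamma,(y,x))=c(\gamma,y)$ does not depend on $x$, and that there is a homomorphism $\delta_0:N\to\Gamma$ such that, for almost all $y$,*

$$c(n,y)=\delta_0(n),\qquad c(\gamma,y)\,\delta_0(n)\,c(\gamma,y)^{-1}=\delta_0(\gamma n\gamma^{-1})\qquad(n\in N,\ \gamma\in\Gamma).\tag{4.a}$$

The group $N$ acts trivially on $Y_1$. So, for almost every $y$, the restriction of $c$ to $N\times\{y\}\times X$ is a cocycle for $N\curvearrowright X$. By 1.3(iii), it is cohomologous to a homomorphism $\delta_y:N\to\Gamma$. The set $\mathrm{Hom}(N,\Gamma)$ is countable, as $N$ is finitely generated. By the Jankov–von Neumann theorem ([Ke95, 18.1]), we can choose $\delta_y$ and the untwisting element of $L^0(X,\Gamma)$ measurably in $y$. We may thus assume that $c(n,(y,x))=\delta_y(n)$.

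Applying the cocycle identity to $\gamma n=(\gamma n\gamma^{-1})\gamma$, we get

$$c(\gamma,(y,nx))\,\delta_y(n)=\delta_{\gamma y}(\gamma n\gamma^{-1})\,c(\gamma,(y,x)).\tag{4.b}$$

Hence, for fixed $\gamma$ and almost every $y$, the set of pairs $(x,x')$ with $c(\gamma,(y,x))=c(\gamma,(y,x'))$ is $N$-invariant. It is non-null, so by mixing it is co-null. Thus $c$ does not depend on $x$.

Now (4.b) says that $\delta_{\gamma y}$ is conjugate to $\delta_y\circ\mathrm{Ad}\,\gamma^{-1}$. In other words, the conjugacy class of $\delta_y$ defines an equivariant map to a countable $\Gamma$-set. By 3.2, this class is essentially constant. After modifying $c$ by a function of $y$, we get that $\delta_y=\delta_0$ is constant, and (4.a) follows. $\dashv$

**Step 2.** *There is $\delta\in\mathrm{Aut}(\Gamma)$ with $c(\gamma,y)=\delta(\gamma)$ almost everywhere, and $\Psi$ is an isomorphism of measure spaces multiplying the measure by $t$.*

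By (4.a), $\ker\delta_0$ is normal in $\Gamma$. If it were non-trivial, it would be infinite, hence ergodic on $X$. Since $\Psi$ is $\ker\delta_0$-invariant, $\Psi(y,x)$ would not depend on $x$, contradicting (2). So $\delta_0$ is injective.

Let $\Gamma'$ be the subgroup generated by the essential values of $c$. After discarding an invariant null set, we may assume that all values of $c$ lie in $\Gamma'$. If $\gamma\Psi(z)=\gamma'\Psi(z')$, then (1) and freeness give $\gamma\Gamma'=\gamma'\Gamma'$. Hence $\gamma\Psi(z)\mapsto\gamma\Gamma'$ is a well defined equivariant map to $\Gamma/\Gamma'$. Its domain is invariant and non-null, so it is co-null in $Z_2$. By 3.2 the map is essentially constant, which forces $\Gamma'=\Gamma$.

By (4.a), $\delta_0(N)$ is therefore a non-trivial normal subgroup of $\Gamma$. Its centralizer is trivial (see 1.4), so (4.a) determines $c(\gamma,y)$ in terms of $\gamma$ alone. Thus $c$ is a homomorphism $\delta:\Gamma\to\Gamma$ extending $\delta_0$. It is onto because $\Gamma'=\Gamma$. Its kernel meets $N$ trivially, hence centralizes $N$, hence is trivial.

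Injectivity of $\delta$, together with (1), shows that $\Psi$ is essentially injective. Its image is invariant and non-null, hence co-null. The scaling property follows from (2). $\dashv$

**Step 3.** *We have $\delta(\Gamma_1)=\Gamma_1$, and*

$$\Psi(v,\omega)=(\psi(v),\Psi_v(\omega)),\qquad v\in\mathbb R^5,\ \omega\in K\times X,$$

*where $\psi$ multiplies Lebesgue measure by $t$, and almost every $\Psi_v$ is a measure preserving isomorphism.*

The group $\Gamma_1$ preserves each fiber of $Z_1\to\mathbb R^5$ and its Haar measure, so it preserves a probability measure equivalent to $\mu$. By Step 2, the same is true of $\delta(\Gamma_1)$ on $Z_2$. Consequently, the image $\Sigma'$ of $\delta(\Gamma_1)$ in $\Sigma$ fixes a positive integrable function on $\mathbb R^5$.

If $\Sigma'$ had finite index, summing finitely many translates would give a $\Sigma$-invariant positive integrable function. This contradicts ergodicity. As $\Sigma'$ is normal, it is trivial by 1.2. So $\delta(\Gamma_1)\subset\Gamma_1$, and the same argument for $\Psi^{-1}$ gives equality.

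By 3.2, the algebra of $\Gamma_1$-invariant functions on either space is $L^\infty(\mathbb R^5)$. Hence $\Psi$ descends to an invertible transformation $\psi$ of $\mathbb R^5$. The fibers have measure one, so $\psi$ multiplies Lebesgue measure by $t$. The assertion about $\Psi_v$ follows from the uniqueness of disintegration. $\dashv$

**Step 4.** *We have $f_1=f_2$ and $t\in H$.*

Choose $\gamma\in\Gamma_1$ such that the image of $\delta(\gamma)$ in $\Lambda$ is the element described in 2.3(c). For almost every $v$, the map $\Psi_v$ conjugates the action of $\gamma$ on the fiber of $Z_1$ over $v$ to the action of $\delta(\gamma)$ on the fiber of $Z_2$ over $\psi(v)$. The latter has the eigenvalue $\exp(2\pi if_2(\psi(v)))$. By 2.3(b) and (2.b),

$$f_2(\psi(v))\in S_{f_1}(v)\cap C=f_1(Qv).$$

The images of $f_1$ and $f_2$ therefore meet, so $f_1=f_2$. By injectivity, $\psi(v)\in Qv$ for almost every $v$. Since $Q$ is countable, $\psi$ agrees with some $q\in Q$ on a set of positive finite measure. Comparing the measures of the images of this set, we get $t=\det q\in H$. $\square$

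*Proof of Theorem 0.1.* For every $f$, the factor $M_f$ has property (T) by 3.3, and a unique Cartan subalgebra by 3.4. Combining 3.3 with 4.1 gives $\mathcal F(M_f)=H$. Partition $C$ into $2^{\aleph_0}$ Cantor sets, and choose a Borel injection of $\mathbb R^5$ into each. By 4.1, the resulting factors are pairwise not stably isomorphic. $\square$

## 5. Free rigid actions with large fundamental group.

*Proof of Theorem 0.3.* We may assume that $H\neq\{1\}$. Put $H_0=\{s>0\mid s^3\in H\}$ and $G_0=\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z^3$. The group $G_0$ has property (T).

**Step 1.** *There is a free, ergodic, probability measure preserving action $G_0\curvearrowright(V,m)$ with the following property. For each $s\in H_0\cap(0,1)$ there is a Borel injection $\phi_s:V\to V$, multiplying $m$ by $s^3$, such that $\phi_s(v')\in G_0\phi_s(v)$ if and only if $v'\in G_0v$.*

Let $\mathbb G=\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb R^3$ act diagonally on $\prod_{h\in H_0}\mathbb R^3/h\mathbb Z^3$. Endow each subgroup $V_h=\{v\mid v_h=0\}$ with its Haar probability measure, and let $V=V_1$. Two points of $V$ lie in the same $\mathbb G$-orbit exactly when they lie in the same $G_0$-orbit.

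The action of $G_0$ on $V$ is ergodic, since that of $\mathrm{SL}_3(\mathbb Z)$ is. Elements with non-trivial linear part have null fixed sets, and non-zero translations have no fixed points because $H_0$ is unbounded. So the action is essentially free.

The map $\sigma_s$ defined by $\sigma_s(v)_h=sv_{h/s}$ normalizes $\mathbb G$ and is a group isomorphism from $V_1$ onto $V_s$. For $v\in V$, let $a(v)\in[0,s)^3$ be the representative of $v_s$. The map $v\mapsto v-a(v)$ preserves $\mathbb G$-orbits and is a bijection from $V$ onto

$$\{v'\in V_s\mid v'_1\in-[0,s)^3+\mathbb Z^3\}.$$

This set has measure $s^3$, and by Fubini's theorem $m$ is carried to its normalized measure. Hence $\phi_s(v)=\sigma_s^{-1}(v-a(v))$ is as required. $\dashv$

**Step 2.** *We construct the rigid action.*

By [FM77], there is a countable group $Q\supset G_0$ of Borel automorphisms of $V$ such that $\phi_s(v)\in Qv$ for all $s$ and $v$. Apply 2.2 to $Q\curvearrowright V$. Let $Q_v$ be the stabilizer of $v$, and let $K_v\subset K$ be the subgroup of $Q_v$-fixed points. Its dual is $\mathbb Z[\tilde Q/Q_v]^3$. This group is torsion-free, so $K_v$ is connected and $\mathrm{SL}_3(\mathbb Z)\subset\Lambda$ acts ergodically on it. Set

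$$Y=\{(v,k)\mid k\in K_v\},\qquad\nu=\int_V\delta_v\times\mathrm{Haar}(K_v)\,dm(v).$$

Since $\Lambda$ commutes with $Q$, the set $Y$ is invariant under $\Lambda\times Q$. This group acts by affine maps between the fibers. Hence $\Lambda\times G_0$ preserves $\nu$ and acts ergodically.

For $\lambda\in\Lambda$, the fixed set in $\{v\}\times K_v$ is empty or a coset of a closed subgroup. By connectedness, it is either null or the whole fiber. The set of $v$ for which it is the whole fiber is $G_0$-invariant, hence null or co-null. So the quotient $\Lambda'$ of $\Lambda$ by the kernel of its action on $(Y,\nu)$ acts essentially freely.

It follows that the property (T) group $G=\Lambda'\times G_0$ acts freely and ergodically on $(Y,\nu)$. The action is rigid by 2.3(a). $\dashv$

**Step 3.** *The maps $\phi_s$ lift to $Y$.*

For $(v,k)\in Y$ and $q\in Q$, the point $q(v,k)$ depends only on $(v,k)$ and $qv$. This has two consequences. First, we can define $\tilde\phi_s(v,k)=q(v,k)$, where $q$ is any element with $qv=\phi_s(v)$. Second, two points of $Y$ lie in the same $(\Lambda\times G_0)$-orbit if and only if they lie in the same $(\Lambda\times Q)$-orbit and their projections lie in the same $G_0$-orbit.

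By Step 1, $\tilde\phi_s$ is therefore an isomorphism of the orbit relation $\mathcal R$ of $G\curvearrowright Y$ onto its restriction to the preimage of $\phi_s(V)$. It multiplies $\nu$ by $s^3$. Thus $s^3\in\mathcal F(\mathcal R)$, and so $H\subset\mathcal F(\mathcal R)$. $\square$

## 6. Final remarks.

**(A). An explicit example.** A single irrational number can be obtained without the constructions above. Let $\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z^3$ act on $\mathbb T^3$, with $a\in\mathbb Z^3$ acting as translation by $\sqrt2\,a$. This action is free and ergodic. It is rigid because its restriction to $\mathrm{SL}_3(\mathbb Z)$ is, so its crossed product has property (T).

Its orbit relation is the restriction to $[0,1)^3$ of the orbit relation of $\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z[\sqrt2]^3\curvearrowright\mathbb R^3$. Multiplication by the unit $1+\sqrt2$ normalizes the latter action. Hence the fundamental group contains $(1+\sqrt2)^3$.

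**(B). Dependence on $H$.** The groups $W$ and $\Gamma$ of 3.1 were chosen before $H$. Thus all the factors in Theorem 0.1 are corners of crossed products of abelian von Neumann algebras by one fixed group.

**(C). Two questions.** Theorem 0.3 gives only an inclusion, and we do not know whether the factors in Theorem 0.1 can be taken to be group measure space factors. Our results also do not decide whether $\mathcal F(L\Gamma)$ can be non-trivial for an ICC property (T) group $\Gamma$.

## References.

[BO08] I. Belegradek, D. Osin: *Rips construction and Kazhdan property (T)*, Groups Geom. Dyn. **2** (2008), 1–12.

[CDHK24] I. Chifan, S. Das, C. Houdayer, K. Khan: *Examples of property (T) II$_1$ factors with trivial fundamental group*, Amer. J. Math. **146** (2024).

[CIOS23a] I. Chifan, A. Ioana, D. Osin, B. Sun: *Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity*, Ann. of Math. **198** (2023), 1261–1303.

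[CIOS23b] I. Chifan, A. Ioana, D. Osin, B. Sun: *Wreath-like products of groups and their von Neumann algebras II: Outer automorphisms*, preprint, 2023.

[Co80] A. Connes: *A factor of type II$_1$ with countable fundamental group*, J. Operator Theory **4** (1980), 151–153.

[CJ85] A. Connes, V. F. R. Jones: *Property T for von Neumann algebras*, Bull. London Math. Soc. **17** (1985), 57–62.

[CT09] Y. Cornulier, R. Tessera: *A characterization of relative Kazhdan property T for semidirect products with abelian groups*, arXiv:0911.3371.

[EJ10] M. Ershov, A. Jaikin-Zapirain: *Property (T) for noncommutative universal lattices*, Invent. Math. **179** (2010), 303–347.

[FM77] J. Feldman, C. C. Moore: *Ergodic equivalence relations, cohomology, and von Neumann algebras I, II*, Trans. Amer. Math. Soc. **234** (1977), 289–359.

[GN87] V. Ya. Golodets, N. I. Nessonov: *T-property and nonisomorphic full factors of types II and III*, J. Funct. Anal. **70** (1987), 80–89.

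[HNN49] G. Higman, B. H. Neumann, H. Neumann: *Embedding theorems for groups*, J. London Math. Soc. **24** (1949), 247–254.

[Io09] A. Ioana: *Relative property (T) for the subequivalence relations induced by the action of SL$_2(\mathbb Z)$ on $\mathbb T^2$*, Adv. Math. **224** (2010), 1589–1617. Numbering follows the 2009 arXiv version.

[IPP08] A. Ioana, J. Peterson, S. Popa: *Amalgamated free products of weakly rigid factors and calculation of their symmetry groups*, Acta Math. **200** (2008), 85–153.

[IV10] A. Ioana, S. Vaes: *Rigid actions need not be strongly ergodic*, arXiv:1006.4502.

[Ka07] M. Kassabov: *Universal lattices and unbounded rank expanders*, Invent. Math. **170** (2007), 297–326.

[Ke95] A. S. Kechris: *Classical descriptive set theory*, Springer, 1995.

[Ma91] G. A. Margulis: *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

[MvN43] F. J. Murray, J. von Neumann: *On rings of operators IV*, Ann. of Math. **44** (1943), 716–808.

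[OW07] Y. Ollivier, D. T. Wise: *Kazhdan groups with infinite outer automorphism group*, Trans. Amer. Math. Soc. **359** (2007), 1959–1976.

[PePo05] J. Peterson, S. Popa: *On the notion of relative property (T) for inclusions of von Neumann algebras*, J. Funct. Anal. **219** (2005), 469–483.

[Po86] S. Popa: *Correspondences*, INCREST preprint, 1986.

[Po06a] S. Popa: *On a class of type II$_1$ factors with Betti numbers invariants*, Ann. of Math. **163** (2006), 809–899.

[Po06b] S. Popa: *Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I*, Invent. Math. **165** (2006), 369–408.

[Po07] S. Popa: *Cocycle and orbit equivalence superrigidity for malleable actions of w-rigid groups*, Invent. Math. **170** (2007), 243–295.

[PV10] S. Popa, S. Vaes: *Actions of $\mathbb F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group*, J. Amer. Math. Soc. **23** (2010), 383–403.

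[PV11] S. Popa, S. Vaes: *Cocycle and orbit superrigidity for lattices in SL$(n,\mathbb R)$ acting on homogeneous spaces*, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011; arXiv:0810.3630.

[PV14] S. Popa, S. Vaes: *Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups*, J. Reine Angew. Math. **694** (2014).

[Sh00] Y. Shalom: *Rigidity of commensurators and irreducible lattices*, Invent. Math. **141** (2000), 1–54.

[Sun20] B. Sun: *Cohomology of group theoretic Dehn fillings I: Cohen–Lyndon type theorems*, J. Algebra **542** (2020), 277–307.

[Suz26] Y. Suzuki: *Examples of property (T) II$_1$ factors with nontrivial fundamental groups*, arXiv:2612.11177.
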